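\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hcb}{\mathrm{H}^2_{\mathrm{cb}}}
\newcommand{\Hb}{\mathrm{H}^2_{\mathrm{b}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Question}{Question}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\title[Approximate Lattices and Twisted Model Sets]{Approximate Lattices and Twisted Model Sets in Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

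\begin{document}

\begin{abstract}
We show that every approximate lattice in a second countable locally compact group is contained in, and commensurable with, a cut-and-project set, once the direct product in Meyer's construction is twisted by a bounded cocycle. The cohomology class of the twist is canonical, and it vanishes exactly for Meyer sets. To prove this we split the second bounded cohomology of the group generated by an approximate lattice. We deduce a criterion for the existence of approximate lattices, and give connected Lie groups that contain uniform approximate lattices but no model set.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{approximate lattice} is a uniformly discrete approximate subgroup of finite covolume in a locally compact group $G$. The notion goes back to Yves Meyer \cite{Mey} for abelian groups. It was extended to other groups by Michael Bj\"orklund and Tobias Hartnick \cite{BH}, and we use the definition of Ehud Hrushovski \cite{Hru}, which includes all uniform approximate lattices. The basic examples are the \emph{model sets}: one intersects a lattice of $G\times H$ with a strip $G\times W_0$, where $W_0$ is a compact neighbourhood of the identity, and projects the result to $G$. Throughout, locally compact groups are second countable unless we say otherwise.

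\begin{Thm*}[Meyer, \cite{Mey}]
Every approximate lattice in a locally compact abelian group lies in a model set.
\end{Thm*}

\begin{Question}[{after \cite[Problem 1]{BH}}]
What form does Meyer's theorem take in an arbitrary locally compact group?
\end{Question}

Simon Machado proved that the theorem holds as stated in connected nilpotent Lie groups \cite{M1}. For simply connected $G$ he showed that $\langle\Lambda\rangle$ is itself a lattice in some $G\times H$. He then treated soluble Lie groups \cite{M2}, amenable groups \cite{M3}, and strong approximate lattices in any group \cite{M5}. Hrushovski \cite{Hru} settled the case of semisimple algebraic groups, and also found the first counterexample, which comes from a quasimorphism (see also \cite{BH2}). The most complete description so far is in \cite{M4}, where approximate lattices in $S$-adic linear groups are parametrised by quasi-cocycles. That paper indicates extensions to Lie groups and to positive characteristic. It also suggests that, in non-linear groups, uniform approximate lattices should be governed by the bounded cohomology of the ambient group.

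The purpose of this article is to answer the question with no hypothesis on $G$ or on $\Lambda$. We change the group law of $G\times H$ by a bounded amount. Let $V\simeq\RR^n$ be a closed normal subgroup of $H$ on which $H$ acts through a compact group $\Ad_V(H)\subset O(V)$. Let $\rho:G\to\Ad_V(H)$ be a continuous homomorphism and $\alpha:G\times G\to V$ a normalised bounded continuous $2$-cocycle for $\rho$. The \emph{twisted product} is the group
\begin{equation}\label{twist}
\begin{gathered}
G\times_\alpha H:=\{(g,h)\in G\times H \mid \rho(g)=\Ad_V(h)\},\\
(g,h)(g',h'):=(gg',\,\alpha(g,g')^{-1}hh').
\end{gathered}
\end{equation}
For $V=0$ it is the direct product. We call $\alpha$ \emph{reduced} if its class in $\Hcb(G,V)$ does not come from a proper submodule of $V$. A \emph{window} is a symmetric compact subset of $H$ whose interior contains the ball of radius $\|\alpha\|_\infty$ in $V$. The first projection is written $\pi_G$.

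\begin{Thm}\label{main}
Let $\Lambda$ be an approximate lattice in a locally compact group $G$, and let $G_0$ be the closure of $\Gamma:=\langle\Lambda\rangle$. Then $G_0$ has finite covolume in $G$, and there is a twisted product $G_0\times_\alpha H$, with $\alpha:G_0\times G_0\to V$ reduced, such that:
\begin{enumerate}[label=(\roman*)]
\item $\pi_G$ maps a lattice $\widehat\Gamma$ of $G_0\times_\alpha H$ isomorphically onto $\Gamma$;
\item for some window $W_0$, the set $\Lambda$ is contained in, and commensurable with,
$$\pi_G\big((G_0\times W_0)\cap\widehat\Gamma\big).$$
\end{enumerate}
If $\Lambda$ is uniform, then $G_0$ is cocompact and $\widehat\Gamma$ can be taken uniform. Moreover:
\begin{enumerate}[label=(\roman*),start=3]
\item conditions (i) and (ii) determine the $G_0$-module $V$ and the class $[\alpha]\in\Hcb(G_0,V)$ up to isomorphism, and $\Lambda$ lies in a model set if and only if $V=0$.
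\end{enumerate}
\end{Thm}

Conversely, every set of the form in (ii) is an approximate lattice of $G$ (Proposition \ref{converse} and Section \ref{existence}). So Theorem \ref{main} characterises approximate lattices up to commensurability. Neither the twist nor the passage to $G_0$ can be avoided (Theorem \ref{nomodel} and Remark \ref{G0}).

Write $\Rad(G)$ for the amenable radical. As a corollary we find exactly which semisimple quotients force Meyer's theorem in its original form. The radical is arbitrary, and the case $S=\{e\}$ is the amenable case of \cite{M3}.

\begin{Cor}\label{cor}
Let $S$ be a connected centre-free semisimple Lie group without compact factors. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item every approximate lattice in every locally compact group $G$ with $G/\Rad(G)\simeq S$ lies in a model set;
\item every simple factor of $S$ is non-Hermitian and has real rank at least $2$.
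\end{enumerate}
\end{Cor}

Theorem \ref{main} rests on a rigidity result for bounded cocycles. By a theorem of Hrushovski, $\Lambda$ is described by a \emph{quasi-model}: a map $f:\Gamma\to H$ that is multiplicative up to a bounded error in a Euclidean normal subgroup $A$ (Section \ref{quasi}). When $A=0$, the group $\Gamma$ is a lattice in $G\times H$ and the next statement is a case of the splitting theorem of Burger and Monod \cite[Theorem 16]{BM}. In general the image of $\Gamma$ in $G\times H/A$ need not be discrete.

\begin{Thm}\label{rigidity}
Let $\Lambda\subset G$ be an approximate lattice that generates a dense subgroup $\Gamma$. Let $f:\Gamma\to H$ be a full quasi-model of $\Lambda$ and put $L:=H/A$. Let $U$ be a finite-dimensional orthogonal $L$-module, and $U_G$ the largest $\Gamma$-submodule on which the action extends continuously to $G$. Then restriction to $\Gamma$ is an isomorphism
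$$\Hcb(G,U_G)\oplus\Hcb(L,U)\longrightarrow\Hb(\Gamma,U).$$
\end{Thm}

Finally, we turn to existence. For simply connected nilpotent Lie groups the question is decided in \cite{M1} by the structure constants. In general it reduces to a question about lattices.

\begin{Thm}\label{criterion}
A locally compact group contains an approximate lattice if and only if it has a closed subgroup $G_0$ of finite covolume such that some twisted product $G_0\times_\alpha H$ contains a lattice.
\end{Thm}

The earlier counterexamples show that a given approximate lattice may fail to lie in a model set. The next result shows that the ambient group may have no model set at all.

\begin{Thm}\label{nomodel}
Let $S$ be a connected centre-free simple Lie group of Hermitian type and real rank at least $2$. There is a central extension $G$ of $S$ by a circle that contains a uniform approximate lattice, and such that $G\times H$ contains no lattice for any locally compact group $H$.
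\end{Thm}

Here is an outline of the proofs. A packing argument shows that the closure of $\Gamma$ in $G\times L$ has finite covolume. The polynomial growth of $A$ shows that $\Gamma$ acts amenably on $G\times L$. These two facts make the product of the Poisson boundaries of $G$ and $L$ an amenable, doubly ergodic $\Gamma$-space, and Theorem \ref{rigidity} follows by the method of \cite{BM}.

For Theorem \ref{main} we apply Theorem \ref{rigidity} to the error term of $f$. The part that comes from $L$ is absorbed into the group law of $H$. The part that comes from $G$ is $\alpha$, and twisting by it turns the graph of $f$ into a lattice. Theorem \ref{nomodel} uses property (T).

The link between approximate subgroups and bounded cohomology is due to Hrushovski \cite{Hru}. Machado \cite{M4} detects Meyer sets by a class in the bounded cohomology of the approximate group itself, and brought the methods of \cite{BM} to the subject. What is new here is that, for every $G$, the obstruction is a continuous class on $G_0$, and that it produces an actual lattice. Unlike \cite{M1} in the nilpotent case, we do not describe $H$ further.

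\section{Definitions}

\subsection{Approximate lattices}

Haar measures are left-invariant and are written $m$, or $m_G$. Two subsets of a group are \emph{commensurable} if each is covered by finitely many left translates of the other.

\begin{Def}
A subset $\Lambda\subset G$ is an \emph{approximate subgroup} if $e\in\Lambda=\Lambda^{-1}$ and $\Lambda^2\subset F\Lambda$ for a finite set $F$. It is an \emph{approximate lattice} if in addition $e$ is isolated in $\Lambda^2$ and $\Lambda\cF=G$ for a Borel set $\cF$ of finite measure. It is \emph{uniform} if $\cF$ can be taken compact.
\end{Def}

Each power of an approximate lattice is covered by finitely many translates of it, so it meets compact sets in finite sets. In particular $\langle\Lambda\rangle$ is countable. If one approximate lattice contains another, the two are commensurable \cite[Lemma A.4]{Hru}.

We will use the following lemma three times. It is a variant of the packing arguments in \cite[Appendix A]{Hru}.

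\begin{Lem}\label{packing}
Let $X$ be a subset of a locally compact group $J$. Suppose that $X\cF=J$ with $m(\cF)<\infty$, and that $N(C):=\sup_{z\in J}|X\cap Cz|$ is finite for all compact $C$. Then every closed subgroup $J_0\supset X$ is unimodular and has finite covolume in $J$. Also $J_0=X\cF_0$ for some $\cF_0\subset J_0$ of finite Haar measure, which is relatively compact if $\cF$ is.
\end{Lem}

\begin{proof}
The set $X$ is countable. For a Borel set $\Omega\subset J$ we have
$$m(\Omega)\le\sum_{x\in X}m(x^{-1}\Omega\cap\cF)=\int_\cF|X\cap\Omega z^{-1}|\,dz.$$
Put $Y:=J_0\backslash J$ and choose a Borel section $s:Y\to J$. In the coordinates $(x,y)\mapsto xs(y)$, left invariance gives $m=m_{J_0}\otimes\nu$ for a $\sigma$-finite measure $\nu$ on $Y$.

Let $C$ be a compact neighbourhood of $e$ in $J_0$, let $x\in J_0$, and take $\Omega=Cxs(Y)$. Each $J_0\cap\Omega z^{-1}$ is a right translate of $C$. Hence
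$$m_{J_0}(Cx)\,\nu(Y)\le N(C)\,m(\cF)\qquad\text{for all }x\in J_0.$$
So $\nu$ is finite and $J_0$ is unimodular. This applies to $J_0=J$ too, so $\nu$ is $J$-invariant by Weil's formula.

Each slice $\cF_y:=\{x\in J_0\mid xs(y)\in\cF\}$ satisfies $X\cF_y=J_0$. By Fubini's theorem, some slice has finite measure.
\end{proof}

\subsection{Bounded cohomology}

A \emph{Hilbert module} is a continuous orthogonal representation on a separable real Hilbert space. A \emph{module} is a finite-dimensional one. The space $\Hcb(G,U)$ consists of the bounded continuous maps $\alpha:G\times G\to U$ with
$$g\cdot\alpha(g',g'')-\alpha(gg',g'')+\alpha(g,g'g'')-\alpha(g,g')=0,$$
modulo the maps $\delta u(g,g'):=g\cdot u(g')-u(gg')+u(g)$ with $u$ bounded and continuous. For discrete groups we write $\Hb$. By alternation, every class contains a \emph{normalised} cocycle, meaning that $\alpha(e,g)=\alpha(g,e)=\alpha(g,g^{-1})=0$.

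Below, a $G$-space is a standard probability space with a non-singular action. We use four known facts.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} A $G$-space $S$ is amenable if and only if there is an equivariant conditional expectation $L^\infty(G\times S)\to L^\infty(S)$. In that case $L^\infty(S\times S',U)$ is relatively injective for every $G$-space $S'$. Bounded cohomology is computed by the invariants of any strong resolution by relatively injective modules. Pull-back maps are computed by any equivariant morphism of such resolutions that extends the map on coefficients. See \cite[\S\S5.3, 5.7, 7.2, 8.4]{Mon}.

\item\label{B2} Every $G$ has a \emph{strong boundary} \cite{Kai}. This is an amenable $G$-space $B$ such that every bounded equivariant map from $B^2$ to a Hilbert module is essentially constant. Consequently $\Hcb(G,U)$ is the space of equivariant alternating cocycles in $L^\infty(B^3,U)$.

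\item\label{B3} A product of strong boundaries is a strong boundary of the product group. If $G_0\subset G$ is closed and of finite covolume, then a strong boundary of $G$ is one of $G_0$, and $\Hcb(G_0,U)$ embeds in $\Hcb(G,\Ind U)$, where $\Ind$ is unitary induction. See \cite[\S3.2 and Corollary 11]{BM}, with compact generation removed by \cite{Kai}.

\item\label{B4} For $R=\Rad(G)$, the map $\Hcb(G/R,U^R)\to\Hcb(G,U)$ is an isomorphism \cite[Corollary 7.5.10]{Mon}. The identity component of $G/R$ is a semisimple Lie group without compact factors \cite[Theorem 3.3.3]{BM}.
\end{enumerate}

\begin{Lem}\label{openkernel}
If $\alpha:G\times G\to V$ is reduced, then the action of $G$ on $V$ has open kernel.
\end{Lem}

\begin{proof}
By \ref{B4} the class comes from $V^R$, so $V=V^R$. The identity component of $G/R$ has no non-trivial finite-dimensional orthogonal representation. So the action factors through a totally disconnected group, and $O(V)$ has no small subgroups.
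\end{proof}

\subsection{Twisted model sets}

A \emph{Euclidean subgroup} of $H$ is a closed normal subgroup $A\simeq\RR^n$ with a conjugation-invariant inner product. We write it additively when convenient. A \emph{ball} of $A$ is always closed and centred at $0$. Balls are invariant under conjugation, so $Dh=hD$ for every ball $D$ and every $h\in H$.

Consider a twisted product $E:=G\times_\alpha H$. The cocycle identity and the condition $\rho(g)=\Ad_V(h)$ make the law \eqref{twist} associative. Since $\alpha$ is normalised, the inverse of $(g,h)$ is $(g^{-1},h^{-1})$. So $E$ is a locally compact group for the topology induced by $G\times H$.

Since $\Ad_V(H)$ is compact, the open mapping theorem gives a compact set $W_1\subset H$ with $\Ad_V(W_1)=\Ad_V(H)$. Thus $\pi_G:E\to G$ is onto, and its kernel is the centraliser of $V$ in $H$. Integrating along the fibres gives, for $W\subset H$ compact and $\Omega\subset G$ Borel,
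\begin{equation}\label{fubini}
c_W\,m_G(\Omega)\le m_E\big(E\cap(\Omega\times W)\big)\le C_W\,m_G(\Omega).
\end{equation}
Here $C_W<\infty$, and $c_W>0$ whenever the interior of $W$ contains $W_1$.

\begin{Def}
For a lattice $\widehat\Gamma\subset G\times_\alpha H$ and a window $W$, the set $P(W):=\pi_G((G\times W)\cap\widehat\Gamma)$ is a \emph{twisted model set}. It is a \emph{model set} if $V=0$ and $\widehat\Gamma$ projects injectively to $G$ and densely to $H$. An approximate lattice contained in a model set is a \emph{Meyer set}.
\end{Def}

\begin{Prop}\label{converse}
The twisted model sets attached to a lattice $\widehat\Gamma$ are approximate lattices in $G$, and they are commensurable with each other. They are uniform if $\widehat\Gamma$ is.
\end{Prop}

\begin{proof}
Let $D$ be the ball of radius $\|\alpha\|_\infty$ and let $W,W'$ be windows. Choose a neighbourhood $O$ of $e$ with $DO\subset W$. Cover $W'$ by finitely many sets $O_i$ with $O_i^{-1}O_i\subset O$. If $x,y\in\widehat\Gamma\cap(G\times O_i)$, then $x^{-1}y\in G\times W$. So finitely many translates of $P(W)$ cover $P(W')$.

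The set $P(W)$ is symmetric and meets compact sets in finite sets, and $P(W)^2\subset P':=P(DW^2)$. So $P(W)$ is an approximate subgroup and $e$ is isolated in its square.

By commensurability it remains to show that $P'$ has finite covolume when $W$ is large enough that $c_W>0$. Take an open set $O'\ni e$ with $O'O'^{-1}\cap P'=\{e\}$, and cover $G$ by translates $O'g_1,O'g_2,\dots$. Put
$$\Omega_i:=O'g_i\smallsetminus P'(\Omega_1\cup\dots\cup\Omega_{i-1}),\qquad\Omega:=\bigcup_i\Omega_i.$$
Then $P'\Omega=G$, and $\lambda\Omega\cap\Omega=\emptyset$ for $\lambda\in P'\smallsetminus\{e\}$. If $x$ and $\gamma x$ both lie in $E\cap(\Omega\times W)$ with $\gamma\in\widehat\Gamma$, then $\gamma$ therefore belongs to the finite set $\widehat\Gamma\cap(\{e\}\times DW^2)$. Hence $E\cap(\Omega\times W)$ has finite measure, and so does $\Omega$ by \eqref{fubini}.

Finally, suppose $E=\widehat\Gamma C$ with $C$ compact. Lift $g\in G$ to $G\times W_1$ and write the lift as $\gamma c$. The $H$-coordinate of $\gamma$ lies in a fixed window $W'$. Thus $G=P(W')\pi_G(C)$.
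\end{proof}

\section{Approximate Lattices in Locally Compact Groups}

In this section $\Lambda\subset G$ is an approximate lattice and $\Gamma:=\langle\Lambda\rangle$. We prove Theorem \ref{rigidity}, Theorem \ref{main} and Corollary \ref{cor}, in that order.

\subsection{Quasi-models of approximate lattices}\label{quasi}

\begin{Def}
Let $A$ be a Euclidean subgroup of $H$. A map $f:\Gamma\to H$ is a \emph{quasi-model} of $\Lambda$ if:
\begin{enumerate}[label=(\roman*)]
\item the \emph{defect} $b(\gamma,\gamma'):=f(\gamma)f(\gamma')f(\gamma\gamma')^{-1}$ takes its values in a ball of $A$;
\item $f(\Lambda)$ is relatively compact, and the preimage of each compact set lies in a power of $\Lambda$.
\end{enumerate}
It is \emph{full} if $f(\Gamma)D$ is dense in $H$ for some ball $D$.
\end{Def}

We write $\tau:\Gamma\to L:=H/A$ for the induced homomorphism. Then $A$ is an $L$-module and $b$ is a bounded cocycle of $\Gamma$. If $u:\Gamma\to A$ is bounded, then $u^{-1}f$ is a quasi-model with defect $b-\delta u$. We write $x\approx y$ when $xy^{-1}$ stays in a fixed ball of $A$. This relation is compatible with products and inverses.

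Our starting point is the following theorem. A second proof is given in \cite{KP}.

\begin{Thm}[{Hrushovski, \cite[Theorem 4.2]{Hru}}]\label{hrushovski}
Let $\Lambda$ be an approximate subgroup. There are a locally compact group $H$, a compact conjugation-invariant set $\Delta\subset H$, and a map $f:\langle\Lambda\rangle\to H$ that satisfies (ii) above and whose defect takes its values in $\Delta$.
\end{Thm}

Up to finite index, the next two statements are essentially in \cite[\S5]{Hru} and \cite[Lemma 2.8]{M5}. We need them for all of $\Gamma$, so we give proofs.

\begin{Lem}\label{euclid}
The approximate lattice $\Lambda$ has a quasi-model.
\end{Lem}

\begin{proof}
Take $H$, $\Delta$ and $f$ from Theorem \ref{hrushovski}. Dividing $H$ by a compact normal subgroup preserves their properties. So we may pass to an open $\sigma$-compact subgroup and, by the Kakutani--Kodaira theorem, assume that $H$ is second countable.

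The normal subgroup $N:=\overline{\langle\Delta\rangle}$ is compactly generated. Its elements with relatively compact conjugacy class form a dense subgroup. In a compactly generated group these elements form a closed subgroup \cite[Theorem 2.8]{Cor}. A compactly generated group with relatively compact conjugacy classes has a largest compact normal subgroup, with quotient $\RR^p\times\ZZ^q$ \cite[Theorem 3.20]{GM}. Dividing by this characteristic subgroup, we may assume that $N=\RR^p\times\ZZ^q$.

The action of $H$ on $N$ extends linearly to $A:=\RR^{p+q}$. It preserves the compact spanning set $\Delta$, and hence an inner product. Now $H$ embeds as a closed subgroup of $(A\rtimes H)/\{(-n,n)\mid n\in N\}$. In this group $A$ is a Euclidean subgroup containing $\Delta$.
\end{proof}

\begin{Lem}\label{trim}
Let $f:\Gamma\to H$ be a quasi-model. After replacing $H$ by a subgroup containing $A$ and $f(\Gamma)$, with a finer locally compact topology, $f$ is still a quasi-model and there is an $H$-invariant subspace $A'\subset A$ such that:
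\begin{enumerate}[label=(\roman*)]
\item $A'$ is at finite Hausdorff distance from $A\cap\overline{f(\Gamma)}$;
\item for every compact $C\subset L$, the image of $f(\tau^{-1}(C))$ in $H/A'$ is relatively compact;
\item the induced map $\Gamma\to H/A'^\perp$ is a full quasi-model, with Euclidean subgroup $A/A'^\perp$.
\end{enumerate}
In particular, $\Lambda$ has a full quasi-model.
\end{Lem}

\begin{proof}
We first change the topology as in Machado's theorem on closed approximate subgroups \cite{M3}. Let $D$ be a ball of positive radius containing the defect, and put
$$X:=\overline{f(\Lambda)\cup f(\Lambda)^{-1}\cup\{e\}}\,D.$$
Since $f(\Lambda^2)\subset f(F)f(\Lambda)D$ for a finite set $F$, and every ball is covered by finitely many translates of $D$, the set $X$ is a compact approximate subgroup. The group $\bigcup_kX^k$ contains $A$ and $f(\Gamma)$.

Cover $X^k$ by finitely many translates $xX$. Those that contain $e$ lie in $X^2$, and the others miss a neighbourhood of $e$. So all the $X^k$ with $k\ge2$ coincide with $X^2$ near $e$. It follows that the sets $X^2\cap O$, with $O$ a neighbourhood of $e$ in $H$, define a group topology on $\bigcup_kX^k$. It agrees with the old topology on each $X^k$ and on $A$. It is locally compact and second countable. We rename this group $H$; then $f$ is still a quasi-model.

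Put $\Xi:=\overline{f(\Gamma)}$. Every compact set now lies in some $X^k$, hence in $\overline{f(\Lambda^k)}A$. In particular $H=\Xi A$. Products and inverses of elements of $\Xi$ lie in $\Xi D^2$. So $T:=\Xi\cap A$ is at finite Hausdorff distance from an approximate subgroup of $A$. By Schreiber's theorem \cite{Sch,Fish}, every approximate subgroup of $\RR^n$ is at finite Hausdorff distance from a subspace. This gives $A'$ and (i). For $\xi\in\Xi$, the set $\xi T\xi^{-1}$ lies within bounded distance of $T$. So $A'$ is invariant under $\Xi A=H$.

If $\tau(\gamma)\in C$, there is $\xi$ in a fixed compact subset of $\Xi$ with $\xi^{-1}f(\gamma)\in A$. This element is within bounded distance of $T$, hence of $A'$. This proves (ii).

For some balls $D_1,D_2$ we have $H=\Xi A=\Xi TD_1A'^\perp=\Xi D_2A'^\perp$, which gives fullness in (iii). If $f(\gamma)\in CA'^\perp$ with $C\subset H$ compact, then (ii) gives a compact $C'$ with $f(\gamma)\in C'A'$. The set $CA'^\perp\cap C'A'$ is compact, so $\gamma$ lies in a fixed power of $\Lambda$. This proves (iii).
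\end{proof}

\subsection{Rigidity}

In this subsection $\Gamma$ is dense in $G$ and $f:\Gamma\to H$ is a full quasi-model. Put
$$\widehat\gamma:=(\gamma,f(\gamma))\in G\times H,\qquad\widehat\Gamma:=\{\widehat\gamma\mid\gamma\in\Gamma\},\qquad J:=G\times L.$$
We map $\Gamma$ to $J$ by $\gamma\mapsto(\gamma,\tau(\gamma))$. Let $M$ be the closure of its image, and $\widetilde M$ the preimage of $M$ in $G\times H$. Fix $\cF$ of finite measure with $\Lambda\cF=G$.

\begin{Lem}\label{covolume}
\begin{enumerate}[label=(\roman*)]
\item For compact $C\subset G\times H$, the numbers $|\widehat\Gamma\cap Cz|$ and $|\widehat\Gamma\cap zC|$ are bounded independently of $z$.
\item There is a compact set $W\subset H$ such that $G\times H=\widehat\Gamma(\cF\times W)$.
\item The subgroup $M$ has finite covolume in $J$.
\end{enumerate}
\end{Lem}

\begin{proof}
The set $\widehat\Gamma$ meets compact sets in finite sets, because the powers of $\Lambda$ do. If $\widehat\gamma,\widehat\eta\in Cz$, then $\widehat{\gamma\eta^{-1}}\approx\widehat\gamma\,\widehat\eta^{-1}\in CC^{-1}$. This leaves boundedly many possibilities for $\gamma\eta^{-1}$. The case of $zC$ is symmetric, so (i) holds.

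By fullness, $H=f(\Gamma)W'$ with $W'$ compact. Given $(g,h)$, write $h=f(\gamma)w$ and $\gamma^{-1}g=\lambda x$, with $w\in W'$, $\lambda\in\Lambda$ and $x\in\cF$. Then $g=\gamma\lambda x$, and $f(\gamma\lambda)^{-1}h\approx f(\lambda)^{-1}w$ lies in a fixed compact set. This proves (ii).

For (iii), apply Lemma \ref{packing} to $\widehat\Gamma\subset\widetilde M\subset G\times H$, and note that $\widetilde M\backslash(G\times H)=M\backslash J$.
\end{proof}

\begin{Lem}\label{amenable}
Every amenable $J$-space $S$ is an amenable $\Gamma$-space.
\end{Lem}

\begin{proof}
Fix a compact neighbourhood $C$ of $e$ in $\widetilde M$. For $z\in\widetilde M$ put
$$\ell(z):=\inf\{|a|\mid a\in A,\ z\in aC\}\in[0,\infty].$$
This is a Borel function, and $\ell(az)\le\ell(z)+|a|$ for $a\in A$. As $\Gamma$ is dense in $M$, the value $\ell(\widehat\gamma^{-1}z)$ is finite for some $\gamma$.

If $\ell(\widehat\gamma^{-1}z)<r$, then $\widehat\gamma\in zD_rC^{-1}$, where $D_r$ is the ball of radius $r$. This ball is covered by $O(1+r^{\dim A})$ translates of $D_1$. By Lemma \ref{covolume}(i) there are $O(1+r^{\dim A})$ such $\gamma$. So for $\varepsilon>0$ we can define probability measures on $\Gamma$ by
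$$\mu^\varepsilon_z(\gamma):=\frac{\exp(-\varepsilon\ell(\widehat\gamma^{-1}z))}{\sum_{\eta\in\Gamma}\exp(-\varepsilon\ell(\widehat\eta^{-1}z))}.$$

Let $z'=a\widehat{\gamma_0}z$ with $a\in A$. For every $\gamma$ we have $\widehat{\gamma_0\gamma}^{-1}z'=a'\,\widehat\gamma^{-1}z$ with $|a'|\le c:=|a|+\|b\|_\infty$. Hence
$$e^{-2\varepsilon c}\,\gamma_0\mu^\varepsilon_z\le\mu^\varepsilon_{z'}\le e^{2\varepsilon c}\,\gamma_0\mu^\varepsilon_z.$$
Compose $z\mapsto\mu_z^\varepsilon$ with a Borel section $M\to\widetilde M$ and an $M$-equivariant Borel map $J\to M$. We obtain Borel families $(\mu^\varepsilon_x)_{x\in J}$ such that
$$\|\mu^\varepsilon_{\gamma_0x}-\gamma_0\mu^\varepsilon_x\|_1\longrightarrow0\quad(\varepsilon\to0)\qquad\text{for all }\gamma_0\in\Gamma,\ x\in J.$$

Define $\Phi_\varepsilon:L^\infty(\Gamma\times S)\to L^\infty(J\times S)$ by $\Phi_\varepsilon\varphi(x,s):=\sum_\gamma\mu^\varepsilon_x(\gamma)\varphi(\gamma,s)$. Let $\Phi$ be a pointwise weak-$*$ cluster point as $\varepsilon\to0$. It is positive, unital and $L^\infty(S)$-linear. It is $\Gamma$-equivariant by dominated convergence. Composing $\Phi$ with a $J$-equivariant conditional expectation $L^\infty(J\times S)\to L^\infty(S)$, we conclude by \ref{B1}.
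\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
A sum of two $\Gamma$-submodules on which the action extends to $G$ has the same property, by density. So $U_G$ is well defined.

Let $B$ and $B'$ be strong boundaries of $G$ and $L$. By \ref{B3} and Lemma \ref{covolume}(iii), $S:=B\times B'$ is a strong boundary of $J$ and of $M$. The action of $M$ on $L^\infty(S^2,U)$ is weak-$*$ continuous, so $\Gamma$-invariant elements are $M$-invariant. Thus
\begin{equation}\label{ergodic}
\text{every $\Gamma$-equivariant element of }L^\infty(S^2,U)\text{ is constant.}
\end{equation}

Let $K^{p,q}$ be the space of functions in $L^\infty(B^{p+1}\times B'^{\,q+1},U)$ that are alternating in the $B$-variables and in the $B'$-variables. The usual homogeneous differentials $d$ and $d'$ in the two groups of variables make this a double complex. Integration over the first $B$-variable, and then over the first $B'$-variable, gives a bounded contracting homotopy of the augmented total complex. So the total complex is a strong resolution of $U$. Each $K^{p,q}$ is an equivariant direct summand of $L^\infty(B^{p+1}\times B'^{\,q+1},U)$. It is therefore relatively injective for $\Gamma$, by Lemma \ref{amenable} and \ref{B1}. Hence the invariants of the total complex compute $\Hb(\Gamma,U)$.

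By \eqref{ergodic}, the invariants in $K^{1,0}$, $K^{0,1}$ and $K^{1,1}$ are constant. Being alternating, they vanish. So $\Hb(\Gamma,U)$ is the space of invariant pairs $(c,c')\in K^{2,0}\oplus K^{0,2}$ with
$$dc=d'c=0,\qquad dc'=d'c'=0.$$
The equation $d'c=0$ says that $c$ does not depend on its $B'$-variable, and similarly for $c'$. So $c$ and $c'$ are arbitrary $\Gamma$-equivariant alternating cocycles in $L^\infty(B^3,U)$ and $L^\infty(B'^{\,3},U)$.

Since $\tau(\Gamma)$ is dense in $L$, the cocycle $c'$ is $L$-equivariant. By \ref{B2}, the cocycles $c'$ make up $\Hcb(L,U)$.

Let $U'$ be the span of the essential range of $c$. The map $\xi\mapsto\xi\circ c$ embeds the dual of $U'$ in $L^\infty(B^3)$, equivariantly for $\Gamma$. Its image is finite-dimensional, hence weak-$*$ closed, hence $G$-invariant by density. So the action on $U'$ extends continuously to $G$, and $c$ is $G$-equivariant. Thus the cocycles $c$ make up $\Hcb(G,U_G)$.

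Finally, the inclusions of the alternating complexes on $B$ and on $B'$ into $K^{\bullet,0}$ and $K^{0,\bullet}$ are $\Gamma$-morphisms of resolutions. By \ref{B1} they induce the restriction maps.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We have $|\Lambda\cap Cz|\le|\Lambda^2\cap CC^{-1}|$ for all compact $C$. So Lemma \ref{packing} shows that $G_0$ has finite covolume and that $\Lambda$ is an approximate lattice in $G_0$. If $\Lambda$ is uniform in $G$, then $G_0$ is cocompact and $\Lambda$ is uniform in $G_0$.

\begin{proof}[Proof of existence]
Take a full quasi-model $f:\Gamma\to H$ with defect $b$. By Theorem \ref{rigidity}, applied to $G_0$ and $U=A$, we can write
$$b(\gamma,\gamma')=\alpha(\gamma,\gamma')+\beta(\tau(\gamma),\tau(\gamma'))+\delta u(\gamma,\gamma').$$
Here $u:\Gamma\to A$ is bounded, and $\alpha$ and $\beta$ are normalised bounded continuous cocycles of $G_0$ and $L$. The values of $\alpha$ lie in a $G_0$-submodule $V\subset A_{G_0}$. We choose $V$ of minimal dimension, so that $\alpha$ is reduced. Let $\rho$ be the action of $G_0$ on $V$. Since $\tau(\Gamma)$ is dense in $L$, the subgroup $V$ is normal in $H$.

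\emph{Step 1: removing $u$ and $\beta$.} Replace $f$ by $u^{-1}f$. Then replace the group law of $H$ by
$$h*h':=\beta(hA,h'A)^{-1}hh'.$$
This is again a locally compact group law on the same space. As $\beta$ is normalised, it changes neither the products with elements of $A$, nor the quotient $L$, nor the action on $A$. Now $f$ is a full quasi-model whose defect is exactly the restriction of $\alpha$.

\emph{Step 2: the twisted product.} By Lemma \ref{openkernel}, $\rho(G_0)=\rho(\Gamma)\subset\Ad_V(H)$. Let $K$ be the closure of $\Ad_V(H)=\Ad_V(L)$ in $O(V)$. The representations $\rho$ and $\Ad_V$ agree on $M$, so there is a well-defined map
$$M\backslash(G_0\times L)\longrightarrow K,\qquad(g,l)\longmapsto\rho(g)^{-1}\Ad_V(l).$$
The invariant probability measure given by Lemma \ref{covolume}(iii) is sent to a measure that is right-invariant under a dense subgroup. This is the Haar measure of $K$, and it is carried by the $\sigma$-compact subgroup $\Ad_V(H)$. Hence $\Ad_V(H)=K$ is compact, and $E:=G_0\times_\alpha H$ is defined.

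\emph{Step 3: the lattice.} Each $\widehat\gamma=(\gamma,f(\gamma))$ lies in $E$, and in $E$ we have
$$\widehat\gamma\cdot\widehat{\gamma'}=\big(\gamma\gamma',\,\alpha(\gamma,\gamma')^{-1}f(\gamma)f(\gamma')\big)=\widehat{\gamma\gamma'}.$$
So $\widehat\Gamma$ is a subgroup of $E$ that $\pi_G$ maps isomorphically onto $\Gamma$. It is discrete by Lemma \ref{covolume}(i). The law of $E$ differs from that of the direct product by elements of a ball $D$. So Lemma \ref{covolume}(ii) gives
$$E=\widehat\Gamma\cdot\big(E\cap(\cF\times DW)\big).$$
The last set has finite measure by \eqref{fubini}. By Lemma \ref{packing}, $\widehat\Gamma$ is a lattice in $E$. It is uniform if $\cF$ is compact.

Finally, let $W_0$ be a window containing $f(\Lambda)$. Then $P(W_0)=f^{-1}(W_0)$ contains $\Lambda$ and lies in a power of $\Lambda$. This proves (i) and (ii).
\end{proof}

For (iii) we compare two quasi-models.

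\begin{Lem}\label{compare}
Let $f_1,f_2$ be quasi-models of $\Lambda$, with Euclidean subgroups $V_1,V_2$. Suppose that the action of $\Gamma$ on $V_i$ extends continuously to $G_0$, and that the defect of $f_i$ is the restriction of a bounded continuous cocycle $\alpha_i$ of $G_0$. Then there is a $G_0$-equivariant linear map $\theta:V_1\to V_2$ with $\theta_*[\alpha_1]=[\alpha_2]$.
\end{Lem}

\begin{proof}
The pair $f:=(f_1,f_2)$ is a quasi-model with Euclidean subgroup $A:=V_1\oplus V_2$. Let $H$, $L$ and $A'$ be given by Lemma \ref{trim}. If $f_1$ is bounded on a subset of $\Gamma$, then this subset lies in a power of $\Lambda$, so $f_2$ is bounded on it too. With Lemma \ref{trim}(i), this gives $A'\cap V_2=0$.

Put $U:=A/A'$ and let $\bar f:\Gamma\to H/A'$ be the induced map. The projection $H/A'\to L$ is a principal bundle under the vector group $U$, so it has a continuous section $s$. Fix a relatively compact open neighbourhood $O$ of $e$ in $L$. Let $(\varphi_\gamma)$ be a locally finite partition of unity subordinate to the open cover $(\tau(\gamma)O)_{\gamma\in\Gamma}$. Taking barycentres in the fibres, define a continuous section
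$$\sigma(l):=\sum_{\gamma\in\Gamma}\varphi_\gamma(l)\ \bar f(\gamma)\,s(\tau(\gamma)^{-1}l).$$

By Lemma \ref{trim}(ii), we have $s(\tau(\eta))\approx\bar f(\eta)$ for $\eta\in\tau^{-1}(O)$. Thus, at $l=\tau(\gamma')$, each point that has non-zero weight is $\approx\bar f(\gamma)\bar f(\gamma^{-1}\gamma')\approx\bar f(\gamma')$. So $\sigma\circ\tau\approx\bar f$ on $\Gamma$.

The defect of $\sigma$ is a continuous cocycle $L\times L\to U$. It is bounded on the dense set $\tau(\Gamma)\times\tau(\Gamma)$, and hence bounded. Its restriction to $\Gamma$ has the same class in $\Hb(\Gamma,U)$ as the defect of $\bar f$, which is the restriction of $(\alpha_1,\alpha_2)\bmod A'$.

We apply Theorem \ref{rigidity} to the full quasi-model of Lemma \ref{trim}(iii), which has the same quotient $L$. Here $U_{G_0}=U$. Since the sum in that theorem is direct, $(\alpha_1,\alpha_2)\bmod A'$ is zero in $\Hcb(G_0,U)$.

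As $V_2$ embeds in $U$, there is an equivariant projection $U\to V_2$. The composite $A\to V_2$ has the form $(v_1,v_2)\mapsto v_2-\theta(v_1)$, and so $[\alpha_2]=\theta_*[\alpha_1]$.
\end{proof}

\begin{proof}[Proof of uniqueness]
Suppose that a twisted product satisfies (i) and (ii). Send $\gamma\in\Gamma$ to the $H$-coordinate of its lift to $\widehat\Gamma$. By Proposition \ref{converse} this is a quasi-model, and its defect is the restriction of $\alpha$. Given two such products, Lemma \ref{compare} gives maps $V_1\to V_2$ and $V_2\to V_1$ that exchange the classes. Both maps are onto because the cocycles are reduced. So they are isomorphisms.

If $V=0$, then $\widehat\Gamma$ is a lattice in $G_0\times H$, and so in $G\times H$. Replacing $H$ by the closure of the projection of $\widehat\Gamma$, we see that $\Lambda$ lies in a model set.

Conversely, suppose that $\Lambda$ lies in a model set $P(W_0)$, with which it is then commensurable. We build a quasi-model that is a homomorphism, as in \cite{M3}. Choose windows $W_n$ for this model set with $W_{n+1}^2\subset W_n$, and put $\Lambda_n:=\Gamma\cap P(W_n)$. The finite intersections $\bigcap_i\gamma_i\Lambda_n\gamma_i^{-1}$, with $\gamma_i\in\Gamma$, form a basis at $e$ for a group topology on $\Gamma$.

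Each $\gamma_i^{-1}\Lambda\gamma_i$ lies in a power of $\Lambda$. So $\Lambda$ splits into finitely many pieces, each contained in one translate of $\gamma_iP(W_{n+1})\gamma_i^{-1}$ for every $i$. Each piece then lies in one translate of $\bigcap_i\gamma_i\Lambda_n\gamma_i^{-1}$. Hence $\Lambda$ is precompact. So is the neighbourhood $\Lambda_0$, which lies in a power of $\Lambda$.

The Hausdorff completion $H_0$ of $\Gamma$ is therefore locally compact and second countable. The preimage of a compact subset of $H_0$ is covered by finitely many translates of $\Lambda_0$. Thus $\Gamma\to H_0$ is a quasi-model with trivial Euclidean subgroup. Lemma \ref{compare} gives $[\alpha]=0$, and $V=0$ because $\alpha$ is reduced.
\end{proof}

\subsection{From Theorem \ref{main} to Corollary \ref{cor}}

\begin{Prop}\label{vanishing}
If $\Hcb(G,\mathcal H)=0$ for every Hilbert module $\mathcal H$, then every approximate lattice in $G$ is a Meyer set.
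\end{Prop}

\begin{proof}
By \ref{B3}, $\Hcb(G_0,V)$ embeds in $\Hcb(G,\Ind V)=0$. So $V=0$ in Theorem \ref{main}.
\end{proof}

For the other direction we need examples. They are of the kind found in \cite[\S7.9]{Hru} and \cite{M4}; we put them in the form \eqref{twist}. Write $\TT:=\RR/\ZZ$ and fix an irrational $t_0\in\TT$.

\begin{Ex}\label{example}
Let $G$ be a central extension of $S$ by $\TT$, and $\Sigma\subset S$ a uniform lattice. Suppose that a subgroup $\Gamma\subset G$ projects onto $\Sigma$ and that $\Gamma\cap\TT=\langle t_0\rangle$. Suppose also that $\psi:\Gamma\to\RR$ is a homogeneous quasimorphism with $\psi(t_0)=1$ that is not a homomorphism.

The closure of $\Gamma$ is the cocompact subgroup $G_0=\Gamma\TT$. The function
$$\alpha(\gamma,\gamma'):=\psi(\gamma)+\psi(\gamma')-\psi(\gamma\gamma')$$
depends only on the images of $\gamma,\gamma'$ in $\Sigma=G_0/\TT$. So it defines a normalised bounded continuous cocycle of $G_0$. Its class is non-zero, since otherwise $\psi$ would be at bounded distance from a homomorphism, and hence equal to it.

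Take $H=V=\RR$. The graph of $\psi$ is a subgroup of $G_0\times_\alpha\RR$. It meets the open subgroup $\TT\times\RR$ in a uniform lattice and projects onto $\Sigma$, so it is a uniform lattice. For large $r$, the set $\Lambda:=\{\gamma\in\Gamma\mid|\psi(\gamma)|\le r\}$ generates $\Gamma$. It is a uniform approximate lattice in $G$ by Proposition \ref{converse}. It is not a Meyer set, by Theorem \ref{main}(iii).
\end{Ex}

\begin{proof}[Proof of Corollary \ref{cor}]
Assume (ii), and write $S=\prod_iS_i$ with $S_i$ simple. Let $\mathcal H$ be a Hilbert $G$-module. By \ref{B4} and the product formula \cite[Theorem 14]{BM}, $\Hcb(G,\mathcal H)$ is a direct sum of spaces $\Hcb(S_i,\mathcal H_i)$ with $\mathcal H_i$ Hilbert modules. These vanish when $S_i$ has rank at least $2$ and finite fundamental group \cite[Theorem 1.4]{MS}. So Proposition \ref{vanishing} gives (i).

Now suppose that $S=S_1\times S'$, where $S_1$ is simple and is Hermitian or of rank one. Choose uniform lattices $\Sigma_1\subset S_1$ and $\Sigma'\subset S'$ \cite{Bor}. It suffices to produce the data of Example \ref{example} for $\Sigma=\Sigma_1\times\Sigma'$.

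If $S_1$ has rank one, then $\Sigma_1$ is a non-elementary hyperbolic group. It has a homogeneous quasimorphism $q$ that is not a homomorphism \cite{EF}. Take $G=S\times\TT$, $\Gamma=\Sigma\times\langle t_0\rangle$ and $\psi(\sigma_1,\sigma',nt_0)=q(\sigma_1)+n$.

If $S_1$ is Hermitian, it has a connected cover $\widetilde S_1$ with infinite cyclic kernel $\langle z\rangle$. This cover has a continuous homogeneous quasimorphism $q$ with $q(z)=1$ (see \cite[\S7]{BIW}). Put
\begin{equation}\label{group}
G_1:=(\widetilde S_1\times\TT)/\langle(z,-t_0)\rangle.
\end{equation}
Then $\widetilde S_1$ injects into $G_1$, and $z$ is sent to $t_0$. Let $\widetilde\Sigma_1$ be the preimage of $\Sigma_1$ in $\widetilde S_1$. Take $G=G_1\times S'$, $\Gamma=\widetilde\Sigma_1\times\Sigma'$ and $\psi(\sigma_1,\sigma')=q(\sigma_1)$.

The class of $\delta q$ in $\Hcb(S_1,\RR)$ is non-zero, because $\widetilde S_1$ is perfect and $q$ is unbounded. Restriction to a lattice is injective \cite[\S8.6]{Mon}. So $\psi$ is not a homomorphism.
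\end{proof}

\begin{Rem}
The vanishing theorem of \cite{MS} also holds for simply connected almost simple groups of rank at least $2$ over non-archimedean local fields of any characteristic. So Proposition \ref{vanishing} applies whenever the quotient of $G$ by some closed amenable normal subgroup is a finite product of such groups.
\end{Rem}

\begin{Rem}\label{G0}
One cannot replace $G_0$ by $G$ in Theorem \ref{main}. Take $S=\mathrm{SO}(3,1)^\circ$ and $G=S\times\TT$ in Example \ref{example}. For every module $V$, \ref{B4} gives $\Hcb(G,V)=\Hcb(S,\RR)\otimes V^{\TT}$, and this is zero because $S$ is not Hermitian \cite{BM}. If $\alpha=\delta u$, then $(g,h)\mapsto(g,u(g)^{-1}h)$ embeds $G\times_\alpha H$ in $G\times H$ with finite covolume. So an approximate lattice contained in a twisted model set over $G$ itself is a Meyer set, whereas $\Lambda$ is not.
\end{Rem}

\section{Criterion for Existence}\label{existence}

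\begin{proof}[Proof of Theorem \ref{criterion}]
Necessity is Theorem \ref{main}(i).

For sufficiency, Proposition \ref{converse} gives an approximate lattice $P\subset G_0$, say $P\cF_0=G_0$ with $\cF_0$ of finite measure. The group $G_0$ is unimodular by Lemma \ref{packing}. As it has finite covolume, $G$ is unimodular too. Let $s$ be a Borel section of $G\to Y:=G_0\backslash G$. By Weil's formula, $\cF:=\cF_0s(Y)$ has finite measure in $G$, and $P\cF=G$. So $P$ is an approximate lattice in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nomodel}]
Let $G=(\widetilde S\times\TT)/\langle(z,-t_0)\rangle$ be the group \eqref{group} for $S_1=S$. We saw in the proof of Corollary \ref{cor} that $G$ contains a uniform approximate lattice. Suppose that $\Delta$ is a lattice in $G\times H$. Since $\TT$ is compact, $\Delta\cap\TT$ is finite and the image $\bar\Delta$ of $\Delta$ in $S\times H$ is a lattice.

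Put $G':=(\widetilde S\times\RR)/\langle(z,-1)\rangle$, a central extension of $S$ by $\RR$. Since $t_0$ has infinite order and $\RR$ is divisible, there is an abstract homomorphism $\phi:\TT\to\RR$ with $\phi(t_0)=1$. It induces an abstract homomorphism $G\to G'$ over the identity of $S$. This homomorphism kills the finite group $\Delta\cap\TT$. So $\bar\Delta$ lifts isomorphically to a subgroup $\Delta'\subset G'\times H$, which is discrete because $\bar\Delta$ is.

The space $Y:=\Delta'\backslash(G'\times H)$ is a principal $\RR$-bundle over $X:=\bar\Delta\backslash(S\times H)$. A continuous section identifies it with $X\times\RR$. The invariant measure of $Y$ then becomes the product of Lebesgue measure with the invariant probability measure of $X$. The group $\widetilde S$ acts on the right by
$$(x,t)\cdot s=(xs,\,t+c(x,s)),$$
where $c$ is continuous, and $z$ acts by $(x,t)\mapsto(x,t+1)$.

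Let $\xi_n\in L^2(Y)$ be the normalised indicator function of $X\times[-n,n]$. Then
$$\|s\xi_n-\xi_n\|^2\le\int_X\min\big(2,|c(x,s)|/n\big)\,dx.$$
By dominated convergence this tends to $0$, uniformly for $s$ in compact sets. The group $\widetilde S$ has property (T), since it is a connected cover of a simple Lie group of higher rank \cite[Theorems 1.6.1 and 1.7.11]{BHV}. So $L^2(X\times\RR)$ contains a non-zero $\widetilde S$-invariant vector. Such a vector is invariant under $t\mapsto t+1$, which is impossible for a square-integrable function.
\end{proof}

\end{document}
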